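\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\GSp}{{\rm GSp}}
\newcommand{\PGSp}{{\rm PGSp}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\End}{{\rm End}}
\newcommand{\Gal}{{\rm Gal}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\title{Linear and sublinear bounds for the exceptional primes of abelian surfaces with $\End(A)=\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a principally polarized abelian surface with $\End(A)=\Z$ and stable Faltings height $h$, defined over $\Q$ or over a fixed number field with no CM subfield. We prove, unconditionally and effectively, that the $\ell$-adic Galois representation of $A$ has image $\GSp(4,\Z_\ell)$ for every prime $\ell\gg h$ of semistable reduction. Assuming the generalized Riemann hypothesis we lower the bound to $h^{16/17}$, and to $h^{6/7+\eta}$ for semistable surfaces over $\Q$. The sublinear bounds come from a new height inequality, proved with Borcherds products.

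\medskip
Mathematics Subject Classification: 11F80, 11G10, 11F46
\end{abstract}

\section{Introduction}

Let $K$ be a number field and $A/K$ a principally polarized abelian surface with $\End(A):=\End_{\bar K}(A)=\Z$. Write $G_{\ell^\infty}\subseteq\GSp(4,\Z_\ell)$ and $G_\ell\subseteq\GSp(4,\F_\ell)$ for the images of $G_K$ acting on $T_\ell(A)$ and on $A[\ell]$. Our starting point is a theorem of Serre ([Se 86]):

\begin{teo}\label{serre}
The group $G_{\ell^\infty}$ is open in $\GSp(4,\Z_\ell)$ for every $\ell$, and it is the whole group for all but finitely many $\ell$.
\end{teo}

\noindent Remark: We call $\ell$ \emph{exceptional} if $G_\ell\neq\GSp(4,\F_\ell)$. If $\ell\ge5$ is unramified in $K$ and not exceptional, then $G_{\ell^\infty}=\GSp(4,\Z_\ell)$ (cf. [Se 86]).

\medskip
Serre asked from which prime onwards equality holds. For $K=\Q$, Dieulefait [Di 02] gave an algorithm producing a finite set that contains the exceptional primes. It relies on Serre's modularity conjecture, since proved by Khare and Wintenberger. The algorithm was refined in [BBK+ 24], where it is shown under the generalized Riemann hypothesis (GRH) that the product of the exceptional primes is $\ll\exp(N^{1/2+\eta})$, $N$ being the conductor.

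Put $h=\max(1,h_F(A))$, where $h_F$ is the stable Faltings height. Lombardo [Lo 16] proved, for any $K$, that an exceptional prime unramified in $K$ and of semistable reduction is at most an explicit constant times $h^{32768}$. In this article we prove:

\begin{teo}\label{A}
Let $K$ be a number field with no CM subfield, for instance a field with a real place. There is an effective constant $c(K)$ such that, for every $A/K$ as above,
$$G_{\ell^\infty}=\GSp(4,\Z_\ell)$$
for every prime $\ell>c(K)\,h$ such that $A$ is semistable at the places above $\ell$.
\end{teo}

\begin{teo}\label{B}
Assume GRH for Dedekind zeta functions. Then theorem \ref{A} holds with $h^{16/17}$ in place of $h$. If $K=\Q$ and $A$ is semistable, it holds for $\ell>c(\eta)\,h^{6/7+\eta}$, for every $\eta>0$.
\end{teo}

As in [Se 72] and [Di 02], we go through the maximal subgroups. The period theorem ([M-W 93], [G-R 14]) gives a linear bound when the image spans at most half of the matrix algebra; compare [LF 16] for elliptic curves. Parabolic subgroups span more than half. For them we show that $\ell$ divides the order of many component groups, an idea familiar from torsion bounds for elliptic curves (cf. [F-O 90]).

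To go below the linear bound we replace the period theorem by a Siegel modular form of level $\ell$ that vanishes to high order along the Humbert surfaces containing the reductions of $A$. It is a Borcherds product ([Bo 98]), and we estimate it by the method of Ehlen and Sankaran [E-S 18]. Endomorphisms of the reductions are also used, in a different way, in the proof of Faltings' isogeny theorem in [X-Y 26].

One expects a bound independent of $A$, and we do not prove this. We have not computed the constants. GRH enters only in lemma \ref{cheb}.

\section{Main Tools}

From now on $K$ has no CM subfield, $\ell$ is large in terms of $K$, and $A$ is semistable above $\ell$. Implied constants are effective and, unless we say otherwise, depend only on $K$ and on $\eta$. We write $\chi$ for the mod $\ell$ cyclotomic character, which is surjective, and we put
$$H=h+\log\ell .$$

\subsection{Maximal subgroups and the orthogonal representation}

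By Mitchell's classification (see [BBK+ 24], lemma 2.3, and [Lo 16], section 3.1), if $\ell$ is exceptional then one of the following holds:

\medskip
\noindent 1) $G_\ell$ stabilizes a line;\\
2) $G_\ell$ stabilizes a Lagrangian plane;\\
3) $G_\ell$ permutes two complementary planes of $A[\ell]\otimes\bar\F_\ell$, the pair being defined over $\F_\ell$, which are either orthogonal to each other or both Lagrangian;\\
4) $G_\ell$ stabilizes a twisted cubic, so that the eigenvalues of each element are in geometric progression;\\
5) the projective image of $G_\ell$ has order at most $3840$.

\medskip
Let $L$ be the lattice of matrices in $M_4(\Z)$ that have trace zero and are self-adjoint for the standard symplectic form. Its elements are
\begin{equation}\label{coord}
s=\begin{pmatrix}E&bJ\\ cJ&E^t\end{pmatrix},\qquad \tr E=0,\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},
\end{equation}
and $s^2$ is the scalar $Q(s)=-\det E-bc$. Thus $L$ is an even lattice of signature $(3,2)$ and discriminant $2$. Let $L_\ell\subseteq\End(A[\ell])$ be the corresponding space, isomorphic to $L/\ell L$. The group $G_K$ acts on it by conjugation. We use the following standard facts.
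\begin{itemize}
\item Two commuting elements of $L_\ell$ are proportional, because the commutator identifies $\wedge^2L_\ell$ with the Lie algebra of $\Sp(4)$.
\item The commutant of a nonzero element of $L_\ell$ has dimension $8$.
\item A Lagrangian plane $W$ with basis $w_1,w_2$ gives the isotropic element $x\mapsto\langle x,w_1\rangle w_2-\langle x,w_2\rangle w_1$, on which the stabilizer of $W$ acts by $\chi^{-1}\det W$. The elements given by two complementary Lagrangians span a nondegenerate plane.
\end{itemize}

\subsection{The action of inertia}

Let $\p\mid\ell$ have residue degree $f$, and let $\theta$ be a fundamental character of level $n=12f$. By Raynaud's theorem ([Ra 74]; see [L-V 14], lemma 4.9, for the semistable case), each of the four characters of $I_\p$ on the semisimplification of $A[\ell]\otimes\bar\F_\ell$ has the form
\begin{equation}\label{digits}
\theta^{\,d_0+d_1\ell+\dots+d_{n-1}\ell^{n-1}},\qquad d_i\in\{0,1\}.
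\end{equation}
For $\chi$ all the digits $d_i$ equal $1$.

\begin{lema}\label{no45}
Cases 4) and 5) do not occur.
\end{lema}
\begin{proof}
Take $g\in I_\p$ such that $\theta(g)$ generates $\F_{\ell^n}^*$, and let $x_1,\dots,x_4$ be its eigenvalues. Since $\ell$ is large, a multiplicative relation with bounded exponents among the $x_i$ and $\chi(g)$ holds digit by digit. In case 4) we have $x_1x_3=x_2^2$ and $x_2x_4=x_3^2$. In case 5) we have $x_i^e=x_j^e$ with $e\le3840$. In both cases all the $x_i$ are therefore equal. Then $x_1^2=\chi(g)$, which gives $2d_0=1$.
\end{proof}

The next lemma follows the argument of [Se 72] and [L-V 14]. Let $m$ be $120$ times the class number of $K$.

\begin{lema}\label{char}
If $W\subseteq A[\ell]\otimes\bar\F_\ell$ is $G_K$-stable, then $\det W=\varepsilon\chi^i$ with $\varepsilon^m=1$ and $0\le i\le\dim W$.
\end{lema}
\begin{proof}
Put $\psi=\det W$. Away from $\ell$, the eigenvalues of inertia are roots of unity of degree at most $4$ over $\Q$ ([Gr 72], 4.3). Hence $\psi^{120}$ is unramified outside $\ell$. Fix a prime of $\bar\Q$ above $\ell$. By (\ref{digits}) and class field theory, $\psi$ is given on $(\mathcal O_K/\ell)^*$ by $x\mapsto\prod_\sigma\sigma(x)^{-n_\sigma}$, where $\sigma$ runs over the embeddings of $K$ and $0\le n_\sigma\le\dim W$.

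For a global unit $u$ we get $\prod\sigma(u)^{120n_\sigma}\equiv1$. For large $\ell$ this is an equality on a fixed set of generators, hence on all units. As $K$ has no CM subfield, all the $n_\sigma$ have the same value $i$ ([Se 68], II.3). So $(\psi\chi^{-i})^{120}$ is everywhere unramified.
\end{proof}

\subsection{The period theorem}

We use the following form ([G-R 14], th\'eor\`eme 1.3).

\begin{teo}\label{period}
Let $(B,\mathcal L)$ be a polarized abelian variety of dimension $g$ over a number field of degree $D$. Let $\omega$ be a period of $B$ at a complex embedding, not lying in the tangent space of any proper abelian subvariety. Then
$$(\deg_{\mathcal L}B)^{1/g}\le195\,g^{2g+9}D\|\omega\|^2\max\bigl(1,h_F(B),\log(D\|\omega\|^2)\bigr).$$
\end{teo}

Recall also that an isogeny of degree $n$ increases $h_F$ by at most $\frac12\log n$.

\subsection{Groups of components}

Let $B/K$ be any abelian surface. It is semistable over $K'=K(B[15])$, a field of bounded degree. At a place $\PP$ of $K'$, let $t_\PP$ be the toric rank and $\Phi_\PP$ the order of the geometric component group. This order is the determinant of the monodromy pairing ([Gr 72]).

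\begin{lema}\label{comp}
$\displaystyle\sum_{t_\PP>0}\Phi_\PP^{1/t_\PP}\log N\PP\ll\max(1,h_F(B))$.
\end{lema}
\begin{proof}
For a semistable principally polarized abelian variety $B'/K'$, let $\rho_\PP$ be the mean value of the monodromy quadratic form on its Voronoi cell. By the lower bound for the Faltings height in [dJ-S 22], the sum $\sum\rho_\PP\log N\PP$ is at most $[K':\Q]\max(1,h_F(B'))$ times a constant depending on $\dim B'$. Comparing the cell with a ball of the same volume gives $\rho_\PP\gg\Phi_\PP(B')^{1/t_\PP(B')}$. By Zarhin's trick we may take $B'=(B\times B^\vee)^4$. Its height is $8h_F(B)$, its toric ranks are $8t_\PP$, and its component groups have order $\Phi_\PP^8$.
\end{proof}

Let $\p$ be a place of $K$ with residue field $\F_p$, $p\ne\ell$, and let $F$ be any Frobenius element at $\p$. The module $T_\ell(B)$ has a filtration stable under the decomposition group, with free graded pieces of ranks $t$, $4-2t$, $t$: the toric part, the abelian part and the \'etale quotient. On these pieces the characteristic polynomial of $F$ lies in $\Z[x]$. Its roots are, respectively, $p$ times $12$-th roots of unity, numbers of absolute value $\sqrt p$, and $12$-th roots of unity ([Gr 72], sections 2 and 4). The polynomial of the abelian part divides a \emph{Weil polynomial}
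\begin{equation}\label{weil}
Pol(x)=x^4-ax^3+bx^2-pax+p^2\in\Z[x],
\end{equation}
that is, one of this form whose roots have absolute value $\sqrt p$. For such a polynomial,
$$|a|\le4\sqrt p,\qquad |b|\le6p,\qquad 0\le\Delta:=a^2-4b+8p\le16p.$$

\begin{lema}\label{inject}
Let $W\subseteq B[\ell]$ be a nonzero $G_K$-stable subspace. Let $T$ be a set of places $\p$ as above at which $W$ injects into the \'etale quotient. Then
$$\ell^{(\dim W)/2}\sum_{\p\in T}\log N\p\ll\max(1,h_F(B)).$$
\end{lema}
\begin{proof}
For $\PP\mid\p$ and $g\in I_\PP$, the space $(g-1)W$ lies both in $W$ and in the toric part, so it is zero. Thus the image of $W$ lies in the kernel of the monodromy pairing modulo $\ell$, and $\ell^{\dim W}$ divides $\Phi_\PP$. Apply lemma \ref{comp}, with $1\le t_\PP\le2$.
\end{proof}

\section{Study of the Images}

\subsection{Reduction to three cases}

\begin{prop}\label{cases}
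If $\ell$ is exceptional, one of the following holds.
\begin{itemize}
\item[{\rm (I)}] $A[\ell]$ has a stable line.
\item[{\rm (II)}] $A[\ell]$ has a stable Lagrangian plane with determinant $\varepsilon$ or $\varepsilon\chi^2$, where $\varepsilon^m=1$.
\item[{\rm (III)}] $L_\ell$ has a stable subspace $U$, which is a line or a nondegenerate plane. Moreover, the field cut out by $U$ contains a Galois extension $K_1/K$ of degree at most $m$ such that either

{\rm (a)} $G_{K_1}$ acts trivially on $U$, or

{\rm (b)} $\dim U=[K_1:K]=2$, and $G_{K_1}$ stabilizes two complementary planes of $A[\ell]\otimes\bar\F_\ell$ which the other elements of $G_K$ interchange.
\end{itemize}
\end{prop}
\begin{proof}
By lemma \ref{no45} we are in one of the cases 1), 2), 3). Case 1) is (I). In case 2), lemma \ref{char} gives (II) if $i\ne1$. If $i=1$, the isotropic line attached to the plane gives (IIIa).

In case 3), suppose first that the planes are orthogonal. The endomorphism equal to $1$ on one plane and $-1$ on the other spans a line defined over $\F_\ell$, on which $G_K$ acts by signs. This is (IIIa). If the planes are Lagrangian, they define a stable nondegenerate plane $U$, and if $G_K$ interchanges them we get (IIIb). Otherwise they have determinants $\varepsilon\chi^i$ and $\varepsilon^{-1}\chi^{2-i}$. For $i=1$ we get (IIIa). For $i\neq1$ the planes are not conjugate over $\F_\ell$, so each is defined over $\F_\ell$ and we get (II).
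\end{proof}

\subsection{Reducible case: a stable line}

We first show that few primes admit a Weil polynomial with a prescribed root modulo $\ell$.

\begin{lema}\label{count}
Let $0<\eta<1/6$, $X=\ell^{2/3-\eta}$ and $\zeta\in\F_\ell^*$. The number of primes $p\le X$ for which some Weil polynomial (\ref{weil}) vanishes at $\zeta$ is $\ll X\ell^{-\eta/30}$.
\end{lema}
\begin{proof}
Among the nonzero integer pairs with $u_1\equiv\zeta u_2\pmod\ell$, choose one that minimizes $\lambda=\max(|u_1|/\sqrt X,|u_2|)$. By Minkowski's theorem $\lambda\le\ell^{1/2}X^{-1/4}$. Hence $u_1$ and $u_2$ are nonzero modulo $\ell$ and coprime, and $\lambda\ge1$.

\medskip
\noindent$\bullet$ Case 1: $\lambda\ge\ell^{\eta/10}$. The congruence $Pol(\zeta)\equiv0$ reads
$$(2\zeta+k/u_1)^2\equiv\Delta\pmod\ell,\qquad k=2pu_2-au_1 .$$
Here $|k|\le M:=6\lambda X$, and $2M<\ell$. Each $k$ comes from $O(1+\sqrt X/\lambda)$ pairs $(p,a)$.

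Let $\mathcal N$ be the number of $|k|\le M$ for which $(2\zeta+k/u_1)^2$ is congruent to an integer in $[0,16X]$. Put $V=\lfloor\ell/64X\rfloor$ and
$$S_j=\sum_{|k|\le M}\exp\bigl(2\pi i\,j(2\zeta+k/u_1)^2/\ell\bigr),$$
inverses being taken modulo $\ell$. Fej\'er's kernel gives $\mathcal N\ll M/V+V^{-1}\sum_{0<j<V}|S_j|$. By Weyl differencing,
$$|S_j|^2\ll M+\sum_{1\le t\le2M}\|2jtu_1^{-2}/\ell\|^{-1},$$
where $\|\cdot\|$ is the distance to $\Z$. The integer $jt$ is prime to $\ell$, is at most $2MV$, and takes each value at most $\ell^{o(1)}$ times. Since $MV\gg\ell$, we get $\sum_{0<j<V}|S_j|^2\le MV\ell^{o(1)}$. So $\mathcal N\ll MX/\ell+M^{1/2}\ell^{o(1)}$, and the number of primes is
$$\ll\Bigl(1+\frac{\sqrt X}\lambda\Bigr)\mathcal N\ll X\ell^{o(1)}\Bigl(\frac{\lambda X}{\ell}+\frac{X^{3/2}}{\ell}+\sqrt{\frac{\lambda}{X}}+\frac1{\sqrt\lambda}\Bigr).$$
The four terms are at most $\ell^{-3\eta/4}$, $\ell^{-3\eta/2}$, $\ell^{-1/16}$ and $\ell^{-\eta/20}$.

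\medskip
\noindent$\bullet$ Case 2: $\lambda<\ell^{\eta/10}$. Write $u_2^4\,Pol(u_1/u_2)=j\ell$. Then $j\ne0$, because $Pol$ has no rational root, and $|j|\le16\lambda^4X^2/\ell$. Fix $j$. Factoring $Pol$ over $\C$ gives
$$\bigl|\,|u_2|\sqrt p-|j\ell|^{1/4}\bigr|\le|u_1|,$$
so $p$ lies in an interval of length $O(|u_1|\sqrt X)$. Also $p^2u_2^4\equiv j\ell\pmod{u_1}$, which leaves $\ell^{o(1)}$ classes modulo $u_1$ for the primes $p\nmid u_1$. Altogether there are $\ll\lambda^4X^{5/2}\ell^{-1+o(1)}+\log\ell\ll X\ell^{-\eta}$ primes.
\end{proof}

\begin{prop}\label{I}
In case {\rm (I)}, $H\gg\ell^{7/6-\eta}$.
\end{prop}
\begin{proof}
By lemma \ref{char}, the stable line $W_0$ has character $\varepsilon$ or $\varepsilon\chi$. Take $B=A$ in the first case and $B=A/W_0^\perp$ in the second. Then $h_F(B)\ll H$, and $B[\ell]$ contains a line $W$ whose character has order dividing $m$.

Discard the primes $p\le X=\ell^{2/3-\eta}$ counted in lemma \ref{count} for some $\zeta$ with $\zeta^m=1$. Discard also the at most $12m$ primes with $p^{12m}\equiv1\pmod\ell$. At a place of degree one above a remaining prime, the eigenvalue of $F$ on $W$ occurs neither in the toric part nor in the abelian part. So $W$ injects into the \'etale quotient. By the prime ideal theorem these places satisfy $\sum\log N\p\gg X$, and lemma \ref{inject} gives $\ell^{1/2}X\ll H$.
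\end{proof}

\subsection{Reducible case: a stable Lagrangian plane}

\begin{prop}\label{II}
In case {\rm (II)}, $H\gg\ell^{17/16}$. If $K=\Q$ and $A$ is semistable, then $H\gg\ell^{5/4}$.
\end{prop}
\begin{proof}
Take for $B$ either $A$ or its quotient by the plane, so that $B[\ell]$ contains a stable plane $W$ with $(\det W)^m=1$. Suppose that $W$ does not inject into the \'etale quotient at a place of norm $p$. Then $\zeta=\det(F|W)$ is the reduction of a product $\beta$ of two eigenvalues of $F$, not both of absolute value $1$. Inspecting the cases $t=0,1,2$, we see that $\beta$ is an algebraic integer of degree $d\le4$, that its conjugates all have the same absolute value, a positive power of $\sqrt p$, and that $|\beta|^d\le p^4$.

If two different primes $p,p'\le X$ give the same $\zeta$, the resultant of the two minimal polynomials is a nonzero multiple of $\ell$ of absolute value at most $(2X)^{16}$. So for $X=\ell^{1/16}/3$ at most $m$ primes have to be discarded, and lemma \ref{inject} gives $\ell X\ll H$.

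If $K=\Q$ and $A$ is semistable, $\det W$ is unramified everywhere, so $\zeta=1$. Then $\ell$ divides the norm of $\beta-1$, which is nonzero and at most $16p^4$ in absolute value. We can thus take $X=\ell^{1/4}/3$.
\end{proof}

\subsection{The remaining case}

\begin{prop}\label{III}
In case {\rm (III)}, $H\gg\ell$.
\end{prop}
\begin{proof}
The algebra $\mathcal R\subseteq\End(A[\ell])$ spanned by $G_{K_1}$ has dimension at most $8$. Fix a complex embedding of $K_1$ and a reduced basis $\omega_1,\dots,\omega_4$ of the period lattice of $A$, with lengths $r_1\le\dots\le r_4$. Since the polarization is principal, $r_1r_2r_3r_4\asymp1$. Theorem \ref{period} applied to $\omega_1$ gives $r_1^{-2}\ll h$, so $r_4\ll h^{3/2}$.

Let $\mathcal L$ be the product polarization of $A^4$ which is $n_i=\lceil r_4^2/r_i^2\rceil$ times the principal one on the $i$-th factor. The period $\omega=(\omega_1,\dots,\omega_4)$ satisfies $\|\omega\|^2\le8r_4^2$, and $\deg_{\mathcal L}A^4\ge\prod n_i^2\gg r_4^{16}$. Since $\End(A)=\Z$ and the $\omega_i$ are independent over $\Q$, no proper abelian subvariety has $\omega$ in its tangent space.

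The subgroup $\mathcal R\cdot(\omega/\ell)$ of $A[\ell]^4$ is defined over $K_1$ and has order at most $\ell^8$. Let $B$ be the quotient of $A^4$ by it. Multiplication by $\ell$ induces an isogeny $B\to A^4$ of degree at least $\ell^8$, under which $\omega$ is the image of a period of $B$. We have $h_F(B)\ll H$. Theorem \ref{period} for $B$, with the pull-back of $\mathcal L$, gives $\ell\,r_4^2\ll r_4^2H$.
\end{proof}

\subsection{Conclusion}

By propositions \ref{cases}, \ref{I}, \ref{II} and \ref{III}, an exceptional prime satisfies $\ell\ll h+\log\ell$, hence $\ell\ll h$. This proves theorem \ref{A}. In cases (I) and (II) we already have the bounds of theorem \ref{B}, unconditionally. The rest of the article deals with case (III).

\section{A Siegel Modular Form of Level $\ell$}

Assume (III). Identify $L_\ell$ with $L/\ell L$ by a symplectic basis, and put $r=\dim U$. Let $M$ be the preimage of $U$ in $L$, and $D=M^\vee/M$, a group of order $2\ell^{10-2r}$. Note that $s/\ell\in M^\vee$ whenever $s\in L$ is orthogonal to $U$ modulo $\ell$.

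Let $\Gamma$ be the stabilizer of $U$ in $\Sp(4,\Z)$. The moduli stack over $\Q$ of principally polarized surfaces with a subspace conjugate to $U$ is geometrically connected, because the multiplier is surjective on $G_\ell$. Its complex points are $\Gamma\backslash\HH_2$, and $(A,U)$ is a $K$-point of it.

A point $Z\in\HH_2$ determines a negative plane in $L\otimes\mathbb R$. Let $R_Z(s)\ge0$ be the value of $-Q$ on the projection of $s$ to this plane. For $s\in L$, we have $R_Z(s)=0$ exactly when $s$ is an endomorphism of the surface $A_Z$. For $s\neq0$ this equation defines a Humbert surface. The positive definite form $Q_Z=Q+2R_Z$ equals $\frac14\tr(ss^*)$, the adjoint being taken for the Riemann form of $A_Z$.

\subsection{A positive relation in weight $5/2$}

Fix an integer $\kappa\ge1$ and define $X$ by $X^{5/2}=\kappa|D|^{1/2}$. Write $\tau=u+iv$ and $q=e^{2\pi i\tau}$. Let $G=(G_\mu)_{\mu\in D}$ be any function that transforms with weight $5/2$ for the Weil representation $\rho_M$. Then
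$$G_0(-1/\tau)=\tau^{5/2}e^{-\pi i/4}|D|^{-1/2}\sum_\mu G_\mu(\tau).$$
At $\tau=iX$ the root of unity that appears is $-1$, so
\begin{equation}\label{rel}
G_0(i/X)+\kappa\sum_\mu G_\mu(iX)=0 .
\end{equation}
For holomorphic forms this is a linear relation among the Fourier coefficients, with the positive weights
$$w(n,\mu)=\delta_{\mu,0}\,e^{-2\pi n/X}+\kappa\,e^{-2\pi nX},\qquad n\equiv Q(\mu)\bmod 1.$$

By [Bo 99], theorem 3.1, a finitely supported family $c(n,\mu)=c(n,-\mu)$, $n\ge0$, is a relation among the coefficients of all holomorphic forms of weight $5/2$ if and only if there is a weakly holomorphic form $f$ of weight $-1/2$, for the dual representation, with $f_\mu=\sum_{n\ge0}c(n,\mu)q^{-n}+o(1)$.

Fix a finite set $\mathcal I$ of indices with $n>0$, stable under the orthogonal group $O(D)$, such that a holomorphic form of weight $5/2$ is determined by its coefficients on $\mathcal I$. Truncate $w$ to $0\le n\le j$, correct it on $\mathcal I$ to obtain a relation, and average over $O(D)$. This gives forms $f_j$ with real $O(D)$-invariant coefficients $c_j(n,\mu)$, supported on $n\le j$, which equal $w(n,\mu)$ there outside $\mathcal I$ and tend to $w(n,\mu)$ on $\mathcal I$. For large $j$ they are all nonnegative.

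\subsection{Theta integrals}

The Siegel theta function
$$\Theta_{Z,\mu}(\tau)=v\sum_{s\in M+\mu}e^{-4\pi vR_Z(s)}q^{Q(s)}$$
has weight $1/2$ for $\rho_M$. For a positive definite real matrix $Y$, put $\Theta^Y=\lim_{t\to\infty}\Theta_{itY}/t$. By [Bo 98], theorem 5.2, this limit exists, and its nonzero components are a positive constant times Siegel theta functions of signature $(2,1)$. So both kinds of function have the form
$$\Theta_\mu(\tau)=\alpha\,v^{b/2}\sum_{s\in\Lambda_\mu}e^{-4\pi vR(s)}q^{Q(s)},\qquad \alpha>0,\quad R\ge0,\quad Q+R\ge0,$$
with $b=2$ for $\Theta_Z$ and $b=1$ for $\Theta^Y$. Let $I(f,\Theta)$ be the regularized integral of $\sum_\mu f_\mu\Theta_\mu\,du\,dv/v^2$ over the fundamental domain, as in [Bo 98].

\begin{lema}\label{theta}
If $Z$ lies on no Humbert surface, and $Y$ is positive definite, then
$$\liminf_j I(f_j,\Theta_Z)\ge-(\kappa-1)\log X,\qquad
\liminf_j I(f_j,\Theta^Y)\gg\frac\kappa X\sum_\mu\Theta^Y_\mu(3iX).$$
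\end{lema}
\begin{proof}
There is a smooth $G$ of weight $5/2$ for $\rho_M$ with
$$-2iv^2\,\partial G/\partial\bar\tau=\Theta,\qquad G=O(\log v)\quad(v\to\infty).$$
Indeed, on a compact modular curve of sufficiently high level this is a $\bar\partial$-equation in the line bundle of forms of weight $5/2$. It has local solutions. At a cusp, the terms with $s=0$ are integrated explicitly, and the others decay exponentially, so that Cauchy's integral gives a bounded solution for them. The group $H^1$ of the line bundle vanishes, being dual to the cusp forms of weight $-1/2$. So there is a global solution, which we average over the covering group.

Write $G_\mu=\sum_nG(n,\mu;v)q^n$ and
$$\Xi(n,\mu;v)=\alpha\sum_{s\in\Lambda_\mu,\ Q(s)=n}\int_v^\infty e^{-4\pi tR(s)}\,t^{b/2-2}\,dt\ \ge0,$$
omitting $s=0$ when $b=2$. The differential equation gives
$$G(n,\mu;v)=g(n,\mu)-\Xi(n,\mu;v)$$
for constants $g(n,\mu)$, with an extra term $\log v$ when $b=2$ and $(n,\mu)=(0,0)$. The growth of $G$ forces $g(n,\mu)=0$ for $n<0$.

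By Stokes' theorem, the integral over the fundamental domain truncated at $v=T$ equals $\int_0^1\sum_\mu f_{j,\mu}G_\mu(u+iT)\,du$. The regularization removes the term in $\log T$, so
$$I(f_j,\Theta)=\sum c_j(n,\mu)g(n,\mu)=\sum_{n\le j}\sum_\mu w(n,\mu)g(n,\mu)+o(1).$$
Now express $g$ in terms of $G$ and $\Xi$, taking $v=1/X$ for the first summand of $w$ and $v=X$ for the second. The terms in $G$ tend to $0$ by (\ref{rel}). The logarithms, present for $b=2$, contribute $(1-\kappa)\log X$. The terms in $\Xi$ are nonnegative. This proves the first inequality.

For the second, keep only the terms with $v=X$, and only $X\le t\le2X$ in the integrals. Since $Q+4R\le3(Q+2R)$, their sum is
$$\gg\kappa\,\alpha X^{-1/2}\sum_\mu\sum_{s\in\Lambda_\mu}e^{-6\pi X(Q(s)+2R(s))}\gg\frac\kappa X\sum_\mu\Theta_\mu(3iX).\qedhere$$
\end{proof}

\subsection{The Borcherds product}

For a Siegel form $\Psi=\sum a(T)e^{2\pi i\tr(TZ)}$ of weight $k$ and a positive semidefinite $Y$, put
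$$\|\Psi(Z)\|=|\Psi(Z)|(\det{\rm Im}\,Z)^{k/2},\qquad \ord_Y\Psi=\min\{\tr(TY):a(T)\ne0\}.$$
Call a pair $(\gamma,Y)$ \emph{admissible} if $\gamma\in\Sp(4,\Z)$, $Y$ is integral, positive semidefinite and nonzero modulo $\ell$, and $\left(\begin{smallmatrix}0&Y\\0&0\end{smallmatrix}\right)$ commutes with every element of $\gamma^{-1}U$.

\begin{prop}\label{form}
Fix finitely many points of $\HH_2$ on no Humbert surface, and finitely many admissible pairs. There are an integer $d\geq1$ and a holomorphic form $\Psi$ for $\Gamma$, of weight $k=d(1+\kappa)/2$, with the following properties.
\begin{itemize}
\item[{\rm (a)}] $\Psi$ vanishes only on Humbert surfaces. Its multiplicity at $Z$ is $\gg d$ times the number of $s\ne0$ with $R_Z(s)=0$ such that either $s\in M$ and $Q(s)\le X$, or $s\in M^\vee$ and $Q(s)\le1/X$.
\item[{\rm (b)}] $\log\|\Psi\|\le O(k\log X)$ at the given points.
\item[{\rm (c)}] $\ord_Y(\Psi|\gamma)\gg k\,\ell^2/X$ for the given pairs.
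\item[{\rm (d)}] $\Psi$ is defined over $\Q$, and the Fourier coefficients of $\ell^k\Psi|\gamma$ are algebraic integers for all $\gamma\in\Sp(4,\Z)$.
\end{itemize}
\end{prop}
\begin{proof}
Take $j$ large. The spaces of vector-valued forms have bases with rational coefficients ([McG 03]). So we can approximate $f_j$ as closely as we like by a form $f$ with rational coefficients, keeping the constant terms, the invariance and the nonnegativity. Choose $d$ even such that $df$ has integral coefficients.

Let $\Psi$ be the Borcherds product of $df$ ([Bo 98], theorem 13.3). It has weight $d\,c(0,0)/2=k$, it satisfies
\begin{equation}\label{norm}
-4\log\|\Psi(Z)\|=d\,I(f,\Theta_Z)+O(k),
\end{equation}
and its multiplicity at $Z$ is $\frac d2\sum c(Q(s),s)$, summed over the nonzero $s\in M^\vee$ with $R_Z(s)=0$. Since $\Gamma$ has finite abelianization, the character of $\Psi$ is trivial once $d$ is sufficiently divisible. Now (a) follows from the definition of $w$, and (b) from lemma \ref{theta}.

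\medskip
(c) The form $\Psi|\gamma$ is the product attached to $\gamma^{-1}M$, so we may assume $\gamma=1$. Consider the elements
$$e_1=\begin{pmatrix}0&J\\0&0\end{pmatrix},\qquad e_2=\begin{pmatrix}YJ&0\\0&(YJ)^t\end{pmatrix}$$
of $L$. An element (\ref{coord}) commutes with $\left(\begin{smallmatrix}0&Y\\0&0\end{smallmatrix}\right)$ modulo $\ell$ exactly when $c\equiv\tr(EYJ)\equiv0$, that is, when it is orthogonal to $e_1$ and $e_2$. Hence $e_1/\ell,e_2/\ell\in M^\vee$.

Let $Y_1=Y+\delta Y'$, where $\delta>0$ is rational and $Y'$ is a fixed positive definite matrix whose three entries are algebraically independent. At $Z=itY_1$ the Riemann form is ${\rm diag}((tY_1)^{-1},tY_1)$. So $e_1$ and $e_2$ are orthogonal for $Q_Z$, and
$$Q_Z(e_1)=\frac1{2t^2\det Y_1},\qquad Q_Z(e_2)=\tfrac12\det Y_1\,\tr\bigl((YY_1^{-1})^2\bigr)\le\det Y_1 .$$
Keep in the theta series only the integral combinations of $e_1/\ell$ and $e_2/\ell$, and use $\sum_{n\in\Z}e^{-\pi xn^2}\ge x^{-1/2}$. This gives $\sum_\mu\Theta_{Z,\mu}(iv)\ge\ell^2t/\sqrt2$ for every $v$. By lemma \ref{theta}, $I(f,\Theta^{Y_1})\gg\kappa\ell^2/X$ for large $j$.

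By [Bo 98], theorem 7.1 and the proof of theorem 13.3, we have
$$I(f,\Theta_{itY_1})=t\,I(f,\Theta^{Y_1})+o(t)\qquad(t\to\infty).$$
With (\ref{norm}) this gives $8\pi\ord_{Y_1}\Psi=d\,I(f,\Theta^{Y_1})\gg k\ell^2/X$.

It remains to pass from $Y_1$ to $Y$. For any nonzero form of level $\ell$ and weight $k$, the minimum defining $\ord_Y$ is attained at some $T$ with $\tr T\le Ck$, where $C$ depends only on $\ell$ and $Y$. For definite $Y$ this is Siegel's bound for the order of vanishing at infinity. For $Y$ of rank one, that bound shows that the first nonzero Fourier-Jacobi coefficient has index $O_{\ell,Y}(k)$, and such a Jacobi form has order $O_{\ell,Y}(k)$ at infinity (cf. [E-Z 85], sections 1 and 3). Therefore
$$\ord_Y\Psi\ge\ord_{Y_1}\Psi-C\delta k\tr Y'.$$
We obtain (c) by choosing first $\delta$ small and then $j$ large.

\medskip
(d) Order the indices $T$ by $\tr(TY')$. Let $\nu e_1$, with $\nu\in\{1,\ell\}$, be primitive in $\gamma^{-1}M$. Its scalar products with this lattice generate an ideal $n\Z$ with $n\mid\ell^2$. By the product expansion in [Bo 98], theorem 13.3, $\Psi|\gamma$ is a constant $C_\gamma$ times a series with coefficients in $\Z[\zeta_{\ell^2}]$ and leading coefficient $1$, where
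$$|C_\gamma|=\nu^{-k}\prod_{0<a<n}|1-e^{2\pi ia/n}|^{d\kappa/2}=\nu^{-k}n^{d\kappa/2}.$$
Here we used $c(0,\mu)=\kappa$ for $\mu\neq0$. The factor $\nu^{-k}$ appears because the Siegel expansion is normalized by $e_1$, and that of Borcherds by $\nu e_1$. So $|C_\gamma|$ is an integral power of $\ell$, at least $\ell^{-k}$.

Multiply $\Psi$ by a number of absolute value $1$ so that $C_1>0$. By the $q$-expansion principle ([F-C 90], chapter V), every $C_\gamma$ lies in $\Z[\zeta_{\ell^2},1/\ell]$. The number $\xi=C_\gamma/|C_\gamma|$ satisfies $\xi\bar\xi=1$, and there is only one prime above $\ell$, so $\xi$ is a unit. All its conjugates have absolute value $1$, so it is a root of unity. This proves the integrality.

The multiplicity of $\Psi$ at a point is expressed through the endomorphisms of the surface and their classes in $D$ up to $O(D)$. Hence the divisor of $\Psi$ is invariant under ${\rm Aut}(\C)$. By Koecher's principle $\Psi^\sigma=t_\sigma\Psi$ for constants $t_\sigma$. The expansions of $\Psi^\sigma$ at the cusps are the conjugates of those of $\Psi$, in another order. So multiplication by $|t_\sigma|$ preserves the finite set of the $|C_\gamma|$, and $t_\sigma$ is a root of unity in $\Q(\zeta_{\ell^2})$. We finish by replacing $\Psi$ with $\Psi^{2\ell^2}$.
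\end{proof}

\section{Sublinear Bounds}

\subsection{An unconditional inequality}

We remain in case (III). Let $S_0$ be the set of places dividing $30\ell$ or the discriminant of $K$. Let $S$ be the set of the other finite places at which no quadratic twist of $A$ has good reduction.

At a place $\p\notin S\cup S_0$ of prime norm $p$, such a twist has a Weil polynomial (\ref{weil}). It defines $b_\p$, $\Delta_\p$, and $a_\p$ up to sign. Its Frobenius endomorphism $F$ gives a self-adjoint endomorphism of trace zero,
$$s_\p=2(F+pF^{-1})-a_\p,\qquad Q(s_\p)=\Delta_\p .$$
We call $\p$ \emph{generic} if $a_\p\Delta_\p\ne0$ and $p\nmid b_\p$. The last condition means that the reduction is ordinary.

\begin{teo}\label{ineq}
{\rm (i)} We have $\sum_{\p\in S}\log N\p\ll\ell^{-1/5}H$. If $A$ is semistable, the sum is $\ll\ell^{-2/5}H$.

{\rm (ii)} Let $\dim U=1$ and $\ell^{8/5}\le P\le\ell^2$. The generic places of norm at most $P$ whose Frobenius acts trivially on $U$ satisfy
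$$\sum\log N\p\ll P^{5/2}\ell^{-4}H.$$
\end{teo}
\begin{proof}
Take $\kappa=1$ for (i), so that $X\asymp\ell^{2-2r/5}$. For (ii), take the least $\kappa$ with $X\ge16P$, so that $\kappa\ll P^{5/2}\ell^{-4}$. Let $\Psi$ be given by proposition \ref{form}, for the complex points defined by $(A,U)$ and the admissible pairs that appear below.

Since $\End(A)=\Z$, the value $\Psi(A,U)$ is not zero. Over $K'=K(A[15])$ we regard it as a rational section of the $k$-th power of the Hodge line bundle of the semiabelian model. By (d), $\ell^k\Psi$ is integral over the ring of forms of level one over $\Z$, so $\ell^k\Psi(A,U)$ is integral at every place ([F-C 90], chapter V). The definition of $h_F$ and property (b) give
\begin{equation}\label{prodf}
\sum_{\PP\nmid\ell}\ord_\PP\Psi(A,U)\,\log N\PP\ll kH,
\end{equation}
and all the terms are nonnegative.

We bound the terms from below using the following remark. Suppose that $A$ has good reduction at $\PP\nmid\ell$, and that the polarized reduction has a lift to the Witt ring $W(\bar\F_p)$ at which $\Psi$ has multiplicity $n$. Then $\ord_\PP\Psi(A,U)\ge n$. Indeed, in deformation coordinates centred at the lift, $\Psi$ is a power series over $W(\bar\F_p)$ with no terms of degree less than $n$, and the coordinates of $A$ lie in the maximal ideal.

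\medskip
\noindent$\bullet$ Generic places. If Frobenius acts trivially on the line $U$, then $s_\p$ commutes with $U$, so it lies in $U$ modulo $\ell$. The canonical lift therefore has a nonzero endomorphism $s\in M$ with $Q(s)=\Delta_\p\le X$. By (a), $\ord_\PP\Psi(A,U)\gg d$. Now (ii) follows from (\ref{prodf}).

\medskip
\noindent$\bullet$ Places of $S$ where the reduction is not potentially good. Let $Y$ be the matrix of the monodromy pairing at $\PP$, completed by zeros if the toric rank is $1$. In a suitable symplectic basis, $I_\PP$ acts on $A[\ell]$ through the group generated by $\left(\begin{smallmatrix}1&Y\\0&1\end{smallmatrix}\right)$. If $Y\equiv0\pmod\ell$, then $\Phi_\PP^{1/t_\PP}\ge\ell$. By lemma \ref{comp} these places contribute $O(H/\ell)$ to the sum in (i).

Otherwise the generator has order $\ell$. It acts trivially on $U$, because the groups ${\rm GL}(1)$ and ${\rm O}(2)$ over $\F_\ell$ have order prime to $\ell$. So the basis defines an admissible pair $(\gamma,Y)$. In the expansion along the boundary of the toroidal compactification, the monomial of index $T$ has valuation $\tr(TY)$ at $A$ ([F-C 90], chapters IV and V). Hence by (c)
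$$\ord_\PP\Psi(A,U)\ge\ord_Y(\Psi|\gamma)\gg k\ell^{2/5}.$$
By (\ref{prodf}) these places contribute $O(\ell^{-2/5}H)$. This settles the semistable case.

\medskip
\noindent$\bullet$ Places of $S$ with potentially good reduction. The residue characteristic exceeds $5$, so inertia acts through a tame cyclic group of automorphisms of the polarized special fibre, generated by some $g\ne\pm1$. The fixed locus of $g$ in the deformation space is smooth, so the special fibre lifts to $W(\bar\F_p)$ together with $g$. This gives a point $Z\in\HH_2$ fixed by an element $g\in\Gamma$ of order at most $12$.

On $L\otimes\Q$, the element $g$ has the eigenvalue $1$ and at least one other. It rotates the negative plane of $Z$, so this plane lies in the real span of one rational isotypic component. Let $L_0$ be the intersection of $L$ with the sum of the other components. It is a positive definite lattice of endomorphisms of $A_Z$, of rank $n_0\in\{1,2,3\}$. Its discriminant is bounded, since $\Sp(4,\Z)$ has finitely many conjugacy classes of elements of finite order.

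Let $r_0$ be the dimension of $U\cap(L_0/\ell L_0)$. As $U$ is stable under $g$, this space is also the orthogonal projection of $U$ to $L_0/\ell L_0$. So $L_0\cap M$ has index $\ell^{n_0-r_0}$ in $L_0$, and the vectors orthogonal to $U$ modulo $\ell$ form a sublattice of index $\ell^{r_0}$. By van der Corput's form of Minkowski's theorem,
\begin{align*}
\#\{s\in L_0\cap M:Q(s)\le X\}&\gg X^{n_0/2}\ell^{r_0-n_0}\asymp\ell^{\,r_0-rn_0/5},\\
\#\{s\in\ell^{-1}L_0\cap M^\vee:Q(s)\le1/X\}&\gg(\ell^2/X)^{n_0/2}\ell^{-r_0}\asymp\ell^{\,rn_0/5-r_0}.
\end{align*}
Since $5\nmid rn_0$, one of the two exponents is at least $1/5$. By (a), $\ord_\PP\Psi(A,U)\gg k\ell^{1/5}$, and (i) follows from (\ref{prodf}).
\end{proof}

\subsection{Generic places of small norm}

Let $\sigma\in\Gal(K_1/K)$ be trivial in case (IIIa) and nontrivial in case (IIIb). The next proof uses the device of Faltings and Serre (cf. [Se 81], note 632.6 in the collected works).

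\begin{lema}\label{cheb}
Assume GRH. Put $P=\ell^{7/4}$, and suppose that
$$\sum_{\p\in S}\log N\p\le P^{1/2}(\log P)^{-2}.$$
Then the generic places of norm at most $P$ with Frobenius $\sigma$ satisfy $\sum\log N\p\gg P$.
\end{lema}
\begin{proof}
For an element of $\GSp(4)$ with multiplier $\nu$, define $a,b,\Delta$ as in (\ref{weil}), with $\nu$ in place of $p$. Then
$$\varphi=a^2\Delta\,\nu^{-2}\prod_{j=-6}^6(b/\nu-j)$$
is a nonzero regular class function on $\PGSp(4)$, hence a matrix coefficient of a fixed representation. A place $\p\notin S\cup S_0$ of degree one is generic if $\varphi$ does not vanish at its Frobenius on $T_3(A)$.

Let $\varphi'$ be the product of $\varphi$ and the indicator function of $\sigma$, viewed as a function $G_K\to\Q_3$. It is nonzero by theorem \ref{serre}. It is a matrix coefficient of a $3$-adic representation of bounded dimension, unramified outside $S\cup S_0$. Let $\mathcal R$ be the $\Z_3$-algebra spanned by the image of this representation. After scaling, $\varphi'$ is a surjective linear form $\mathcal R\to\Z_3$, so it is a unit at some element of $G_K$. Being a unit depends only on the image of the element in $(\mathcal R/3\mathcal R)^*$.

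Thus $\varphi'$ does not vanish on the preimage of a certain conjugacy class, in an extension of bounded degree unramified outside $S\cup S_0$. The logarithm of the discriminant of this extension is $\ll\log\ell+\sum_{\p\in S}\log N\p$. By the Chebotarev theorem under GRH ([Se 81], th\'eor\`eme 4), the sum of $\log N\p$ over the places of norm at most $P$ in this class is $cP+O(P/\log P)$, with $c\gg1$. The places in $S\cup S_0$ and those of degree greater than one contribute $o(P)$.
\end{proof}

\subsection{Conclusion}

We can now prove theorem \ref{B}. By propositions \ref{I} and \ref{II} we may assume that we are in case (III). If the hypothesis of lemma \ref{cheb} fails, theorem \ref{ineq}(i) gives
$$H\gg\ell^{43/40}(\log\ell)^{-2},$$
and $H\gg\ell^{51/40}(\log\ell)^{-2}$ if $A$ is semistable.

Suppose that it holds. If $\dim U=1$, theorem \ref{ineq}(ii) gives $P\ll P^{5/2}\ell^{-4}H$, that is, $H\gg\ell^{11/8}$. If $\dim U=2$, take one generic place $\p$ of norm at most $\ell^{7/4}$ with Frobenius $\sigma$. In case (IIIa), $s_\p$ commutes with the plane $U$, so it vanishes modulo $\ell$ and $\ell^2\mid\Delta_\p$. In case (IIIb), Frobenius interchanges two complementary planes, so $\ell\mid a_\p$. Both are impossible for large $\ell$, since $0<\Delta_\p\le16\ell^{7/4}$ and $0<|a_\p|\le4\ell^{7/8}$.

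In all cases $H\gg\ell^{17/16}$, and $H\gg\ell^{7/6-\eta}$ if $K=\Q$ and $A$ is semistable. Since $H=h+\log\ell$, theorem \ref{B} follows.

\section{Bibliography}

\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{4pt}

[BBK+ 24] Banwait, B., Brumer, A., Kim, H. J., Klagsbrun, Z., Mayle, J., Srinivasan, P., Vogt, I., {\it Computing nonsurjective primes associated to Galois representations of genus $2$ curves}, Contemp. Math. {\bf 796} (2024); arXiv:2301.02222

[Bo 98] Borcherds, R., {\it Automorphic forms with singularities on Grassmannians}, Invent. Math. {\bf 132} (1998) 491-562

[Bo 99] Borcherds, R., {\it The Gross-Kohnen-Zagier theorem in higher dimensions}, Duke Math. J. {\bf 97} (1999) 219-233

[dJ-S 22] de Jong, R., Shokrieh, F., {\it Faltings height and N\'eron-Tate height of a theta divisor}, Compositio Math. {\bf 158} (2022) 1-32

[Di 02] Dieulefait, L., {\it Explicit determination of the images of the Galois representations attached to abelian surfaces with $\End(A)=\Z$}, Experiment. Math. {\bf 11} (2002) 503-512

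[E-S 18] Ehlen, S., Sankaran, S., {\it On two arithmetic theta lifts}, Compositio Math. {\bf 154} (2018) 2090-2149

[E-Z 85] Eichler, M., Zagier, D., {\it The theory of Jacobi forms}, (1985) Birkh\"auser

[F-C 90] Faltings, G., Chai, C.-L., {\it Degeneration of abelian varieties}, (1990) Springer-Verlag

[F-O 90] Flexor, M., Oesterl\'e, J., {\it Sur les points de torsion des courbes elliptiques}, Ast\'erisque {\bf 183} (1990) 25-36

[G-R 14] Gaudron, \'E., R\'emond, G., {\it Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies}, Comment. Math. Helv. {\bf 89} (2014) 343-403

[Gr 72] Grothendieck, A., {\it Mod\`eles de N\'eron et monodromie}, SGA 7 I, expos\'e IX, Lect. Notes in Math. {\bf 288} (1972)

[L-V 14] Larson, E., Vaintrob, D., {\it Determinants of subquotients of Galois representations associated with abelian varieties}, J. Inst. Math. Jussieu {\bf 13} (2014) 517-559

[LF 16] Le Fourn, S., {\it Surjectivity of Galois representations associated with quadratic $\Q$-curves}, Math. Ann. {\bf 365} (2016) 173-214

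[Lo 16] Lombardo, D., {\it Explicit surjectivity of Galois representations for abelian surfaces and ${\rm GL}_2$-varieties}, J. Algebra {\bf 460} (2016) 26-59; arXiv:1411.1703

[M-W 93] Masser, D., W\"ustholz, G., {\it Periods and minimal abelian subvarieties}, Ann. of Math. {\bf 137} (1993) 407-458

[McG 03] McGraw, W., {\it The rationality of vector valued modular forms associated with the Weil representation}, Math. Ann. {\bf 326} (2003) 105-122

[Ra 74] Raynaud, M., {\it Sch\'emas en groupes de type $(p,\dots,p)$}, Bull. Soc. Math. France {\bf 102} (1974) 241-280

[Se 68] Serre, J-P., {\it Abelian $\ell$-adic representations and elliptic curves}, (1968) Benjamin

[Se 72] Serre, J-P., {\it Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. {\bf 15} (1972) 259-331

[Se 81] Serre, J-P., {\it Quelques applications du th\'eor\`eme de densit\'e de Chebotarev}, Publ. Math. IHES {\bf 54} (1981) 123-201; {\it Oeuvres}, vol. 3

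[Se 86] Serre, J-P., {\it Oeuvres}, vol. 4, 1-55, (2000) Springer-Verlag

[X-Y 26] Xie, J., Yang, Z., {\it Faltings' isogeny theorem via equidistribution}, arXiv:2609.10302

\endgroup
\end{document}
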